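\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bP{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}

\begin{document}

\title[A De Giorgi--Nash theory for general L\'evy measures]
{A De Giorgi--Nash theory for non-local elliptic equations with general L\'evy measures and measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider divergence form operators $L$ with kernels $a(x,y)\nu(dy)$, where $\nu$ is a symmetric L\'evy measure and $a$ is measurable in both variables and lies between two positive constants. We prove that bounded weak solutions of $Lu-\lambda u=f$, with $f\in L_p$ and $p$ large, are H\"older continuous as soon as the symbol $\Psi$ of $\nu$ grows like some positive power of $|\xi|$ or faster. No density, isotropy, scaling condition or matching upper bound is required. We also determine the growth at which the theory breaks down. A bound $\log\Psi(\xi)\geq c\log|\xi|/(\log\log|\xi|)^{\beta}$ forces continuity if and only if $\beta<1$.
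\end{abstract}

\maketitle

\section{Introduction}

Non-local equations with rough kernels describe jump processes in irregular media, and they appear whenever a nonlinear non-local equation is differentiated. This article concerns the operators
$$
Lu(x)=\mathrm{p.v.}\int_{\bR^d}\big(u(x+y)-u(x)\big)\,a(x,y)\,\nu(dy),
$$
where $\nu$ is a symmetric L\'evy measure and $a$ is a Borel function such that
\begin{equation}\label{ell}
1\leq a(x,y)\leq\Lambda,\qquad a(x,y)=a(x+y,-y).
\end{equation}
The second condition says that $L$ is in divergence form. When $a\equiv1$ the operator is denoted by $\cA$. Its symbol is $-\Psi$, where
$$
\Psi(\xi)=\int_{\bR^d}(1-\cos\xi\cdot y)\,\nu(dy).
$$
We ask for which $\nu$ the solutions of $Lu-\lambda u=f$ are continuous for every such $a$. For second-order equations the corresponding question is answered by the theorem of De Giorgi and Nash \cite{Na}.

We recall some related results. For coefficients $a(y)$ independent of $x$ and not necessarily even, Dong and Kim \cite{DK} obtained an $L_p$-theory with $\nu(dy)=|y|^{-d-\alpha}dy$. I.~Kim and K.-H.~Kim \cite{KK} asked how far $\nu$ may be from this model. They treated rotationally invariant densities under two scaling conditions, and their main tool is a H\"older estimate. For singular measures see \cite{DR}. If $a$ depends on $x$, then $L_p$-estimates of the highest order need some continuity in $x$, the right condition in non-divergence form being of square-Dini type \cite{DJK}. For coefficients that are only measurable in $x$, the natural goal is a H\"older estimate.

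Under \eqref{ell}, such estimates are known for kernels comparable to $|y|^{-d-\alpha}$ \cite{Ko,Ka,CCV} and for kernels with weak scaling \cite{CK,CKW}. They are also known for singular measures of a fixed order \cite{DyK} and for sums of one-dimensional stable operators of different orders \cite{ChK}. See also the recent work \cite{Sch}. These approaches use a family of balls on which the upper bounds for the kernel match its lower bounds at every small scale. Some restriction is certainly needed. Barlow, Bass, Chen and Kassmann \cite{BBCK} found a symmetric kernel, lying between $|y|^{-d-\alpha_1}$ and $|y|^{-d-\alpha_2}$ for small $y$, which has a discontinuous bounded harmonic function.

Our first result is that no matching is needed for kernels of the form $a(x,y)\nu(dy)$. Solutions are H\"older continuous under the single condition
\begin{equation}\label{power}
\liminf_{|\xi|\to\infty}|\xi|^{-\alpha}\,\Psi(\xi)>0\qquad\text{for some }\alpha>0.
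\end{equation}
As far as we know, this is new even for absolutely continuous $\nu$ lying between two powers. Condition \eqref{power} holds, for instance, if
\begin{itemize}
\item[(1)] $\nu(dy)\geq|y|^{-d-\alpha}dy$ near the origin, with no upper bound on $\nu$;
\item[(2)] $\nu$ dominates $\sum_{k\geq1}\sum_{i=1}^d2^{\alpha k}(\delta_{2^{-k}e_i}+\delta_{-2^{-k}e_i})$;
\item[(3)] $\cA$ is a sum of one-dimensional operators in $d$ independent directions, each of which satisfies \eqref{power}. Their orders may differ and may oscillate from scale to scale.
\end{itemize}
In particular it follows from the first of the two scaling conditions of \cite{KK}.

Our second result locates the end of the theory. Continuity persists if
$$
\log\Psi(\xi)\geq\frac{c\log|\xi|}{(\log\log|\xi|)^\beta}\qquad\text{for large }|\xi|
$$
with $\beta<1$. It can fail if $\beta=1$, however close $\Lambda$ is to $1$.

A general L\'evy measure comes with no useful family of balls. We therefore compare the semigroup $S_t=e^{tL}$ directly with the convolution semigroup $P_t=e^{t\cA}$. The entropy gained by $P_t$ while $t$ is doubled serves as a dimension $n$ at the time scale $t$. We show that $S_t$ reduces the $L_1$-distance between two nearby solutions by a factor $1-\exp(-Nn\log^2n)$ near that scale. Condition \eqref{power} keeps $n$ bounded on a positive proportion of the scales, which is enough.

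Several ideas are borrowed. The use of entropy and of the logarithm of a solution is due to Nash \cite{Na}, and entropy increments are used to control harmonic functions in \cite{BDKY}. Lemma \ref{relent} is a non-local relative of an estimate in \cite{BRS}. Selecting good scales from a growth bound is familiar from \cite{Kl}. The counterexample confines two L\'evy processes to disjoint regions, as in \cite{BBCK}, and it is close in spirit to the examples of Lyons \cite{Ly}.

Section \ref{s2} contains the main results. We prove entropy estimates in Section \ref{s3} and turn them into oscillation estimates in Section \ref{s4}. The regularity theorems are proved in Section \ref{s5}, and the counterexample is constructed in Section \ref{s6}.

We close this section with some notation. We write $B_r=\{|x|<r\}$, $\nabla_yu(x)=u(x+y)-u(x)$, $\|u\|_p=\|u\|_{L_p(\bR^d)}$ and $(u,v)=\int uv\,dx$. Double integrals are taken with respect to $\nu(dy)\,dx$. The letters $N$ and $c$ denote positive constants which may change from line to line.

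\section{Setting and main results}\label{s2}

Throughout the article $\nu$ is a symmetric measure on $\bR^d\setminus\{0\}$ with $\int(1\wedge|y|^2)\,\nu(dy)<\infty$, and $a$ satisfies \eqref{ell}. Put
$$
\cE^a(u,v)=\frac12\iint a\,\nabla_yu\,\nabla_yv,\qquad\cE=\cE^1,\qquad
\cH=\{u\in L_2:\cE(u,u)<\infty\}.
$$
Then $(\cE^a,\cH)$ is a Dirichlet form. Its generator is $L$, and $S_t=e^{tL}$ is a symmetric, positivity preserving contraction on every $L_p$.

\begin{definition}
A function $u\in L_\infty(\bR^d)$ is a weak solution of $Lu-\lambda u=f$ in an open set $D$ if $\eta u\in\cH$ for all $\eta\in C_0^\infty(D)$ and
$$
\cE^a(u,\varphi)+\lambda(u,\varphi)=-(f,\varphi)
$$
for all $\varphi\in\cH$ with compact support in $D$.
\end{definition}

The following assumption contains a parameter $\beta\geq0$.

\begin{assumption}[$\beta$]\label{A}
There are $\alpha\in(0,2)$ and $\kappa\in(0,1/16)$ such that $\int(1\wedge|y|^2)\,\nu(dy)\leq1/\kappa$ and
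$$
\Psi(\xi)\geq\kappa\exp\Big(\frac{\alpha\log|\xi|}{(\log\log|\xi|)^\beta}\Big),\qquad\forall\,|\xi|\geq1/\kappa.
$$
\end{assumption}

For $\beta=0$ this is condition \eqref{power}. Here is our H\"older estimate.

\begin{theorem}\label{main1}
Let Assumption \ref{A} hold with $\beta=0$. Let $\lambda\geq0$, $p\in[2,\infty]$ and $p>d/\alpha$. There exist $\gamma\in(0,1)$ and $N$, depending only on $d,\alpha,\kappa,\Lambda$ and $p$, with the following properties.

(i) If $f\in L_p(B_1)$, then every weak solution of $Lu-\lambda u=f$ in $B_1$ has a version satisfying
$$
[u]_{C^\gamma(B_{1/2})}\leq N\big((1+\lambda)\|u\|_\infty+\|f\|_{L_p(B_1)}\big).
$$

(ii) For $g\in L_\infty$ and $0<t\leq1$ we have $[S_tg]_{C^\gamma(\bR^d)}\leq Nt^{-1}\|g\|_\infty$.
\end{theorem}

The next two theorems show that $\beta=1$ is critical.

\begin{theorem}\label{main2}
Let Assumption \ref{A} hold with $\beta\in(0,1)$. Let $\lambda\geq0$ and $f\in L_\infty(B_1)$. Then every weak solution of $Lu-\lambda u=f$ in $B_1$ has a version such that, for $x\neq x'$ in $B_{1/2}$,
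$$
|u(x)-u(x')|\leq N\exp\Big(-\Big(\log\frac1{|x-x'|}\Big)^{1/3}\Big)\big((1+\lambda)\|u\|_\infty+\|f\|_{L_\infty(B_1)}\big),
$$
where $N=N(d,\alpha,\beta,\kappa,\Lambda)$.
\end{theorem}

\begin{theorem}\label{main3}
Let $d\geq1$ and $\Lambda>1$. There exist a measure $\nu$ satisfying Assumption \ref{A} with $\beta=1$, a coefficient $a$ satisfying \eqref{ell}, a number $\lambda>0$ and a function $f\in L_\infty$ vanishing near the origin, with the following property. The equation $Lu-\lambda u=f$ in $\bR^d$ has a weak solution $u\in\cH\cap L_\infty$, no version of which is continuous at the origin.
\end{theorem}

\begin{remark}
(i) In Theorem \ref{main3} the function $(\lambda-\cA)^{-1}f$ is continuous, because $P_t$ has a density. Thus the discontinuity is caused by the coefficient alone.

(ii) The constants in Theorem \ref{main1} depend on $\nu$ only through $\alpha$ and $\kappa$. For $\nu(dy)=(2-\sigma)|y|^{-d-\sigma}dy$ they remain bounded as $\sigma\uparrow2$.

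(iii) Theorem \ref{main3} shows that the growth condition is optimal in the scale of Assumption \ref{A}. It does not say that the condition is necessary for each individual $\nu$. Also, the symmetry in \eqref{ell} is used throughout, and we make no claim about equations in non-divergence form.
\end{remark}

As in the classical theory, the linear estimate applies to variational problems.

\begin{corollary}\label{cor}
Let Assumption \ref{A} hold with $\beta=0$. Let $F\in C^1(\bR)$ be even and satisfy $s-t\leq F'(s)-F'(t)\leq\Lambda(s-t)$ for $s>t$, and let $f$ be bounded and Lipschitz. Suppose that $u\in L_\infty$, that $\eta u\in\cH$ for all $\eta\in C_0^\infty$, and that
$$
\frac12\iint F'(\nabla_yu)\,\nabla_y\varphi=-(f,\varphi)
$$
for all compactly supported $\varphi\in\cH$. Then $u\in C^{1+\gamma}(\bR^d)$ for some $\gamma>0$.
\end{corollary}

\section{Entropy estimates}\label{s3}

In Sections \ref{s3}--\ref{s5}, Assumption \ref{A} holds with some $\beta\in[0,1)$, and constants depend only on $d,\alpha,\beta,\kappa,\Lambda$ unless stated otherwise. Until Theorem \ref{osc} we also suppose that
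\begin{equation}\label{supp}
\nu(\{|y|>1\})=0.
\end{equation}

Put $\ell_k=(\log(k+2))^\beta$ for $k\geq1$. If $r=\log|\xi|\geq Nk\ell_k$ with $N$ large, then $\alpha r/(\log r)^\beta\geq2k$, and therefore
$$
2^{-k}\Psi(\xi)\geq\kappa\exp\Big(\frac{\alpha r}{2(\log r)^\beta}\Big)\geq(d+2)r.
$$
It follows that $\int(1+|\xi|)e^{-2^{-k}\Psi(\xi)}d\xi\leq e^{Nk\ell_k}$. Hence $P_t$ is the convolution with an even probability density $p_t$, and
\begin{equation}\label{pt}
\|p_t\|_\infty+\|\nabla p_t\|_\infty\leq e^{Nk\ell_k}\quad(t\geq2^{-k}),\qquad\int|x|^2p_t\,dx\leq t/\kappa.
\end{equation}

Let $\cD$ be the set of bounded $v\geq0$ with $\|v\|_1\leq1$. It is preserved by $S_t$ and $P_t$. For $v\geq0$ and $\delta>0$ define
$$
I(v)=\frac12\iint\nabla_yv\,\nabla_y\log v,\qquad I_\delta(v)=I(v+\delta).
$$
Here $(s-t)\log(s/t)$ means $0$ if $s=t=0$, and $\infty$ if exactly one of $s,t$ vanishes. We have $I_\delta\uparrow I$ as $\delta\downarrow0$. The function $(s-t)\log(s/t)$ is jointly convex and homogeneous of degree one. By Jensen's inequality and translation invariance,
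\begin{equation}\label{jensen}
I_\delta(P_rv)\leq I_\delta(v),\qquad I(P_rv)\leq I(v)\wedge I(p_r),\qquad\forall\,v\in\cD.
\end{equation}
In particular $I(p_r)$ is non-increasing in $r$. With $z=|\log(s/t)|$ we have $|s-t|=(s+t)\tanh(z/2)$, which gives
\begin{equation}\label{elem}
\frac{(s-t)^2}{s+t}\leq\frac12(s-t)\log\frac st,\qquad(s+t)\,z\,(z\wedge1)\leq3(s-t)\log\frac st.
\end{equation}

To avoid questions of convergence we use the regularized entropy
$$
H_\delta(v)=-\int\Phi(v)\,dx,\qquad\Phi(s)=(s+\delta)\log(1+s/\delta)-s.
$$
The function $\Phi$ is convex, $0\leq\Phi(s)\leq s^2/(2\delta)$, and $\Phi'(s)=\log(1+s/\delta)$ is Lipschitz and vanishes at $0$. For $v\in\cD$ the curve $S_tv$ is continuous in $L_2$ for $t\geq0$ and continuously differentiable in $\cH$ for $t>0$. Therefore
\begin{equation}\label{dH}
\frac d{dt}H_\delta(S_tv)=\cE^a\big(S_tv,\Phi'(S_tv)\big)\geq I_\delta(S_tv),
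\end{equation}
with equality if $a\equiv1$.

\begin{definition}
Let $n\geq2$. A time $T\in(0,1]$ is \emph{$n$-regular} if
$$
\int_s^TI(p_r)\,dr\leq n\log_2^2(2T/s),\qquad\forall\,s\in(0,T].
$$
\end{definition}

\begin{lemma}\label{regular}
There is a constant $N_0\geq2$ such that $T=1$ is $N_0$-regular and, for every integer $K\geq1$, at least $K/2$ of the times $2^{-k}$, $K\leq k\leq2K$, are $N_0\ell_K$-regular.
\end{lemma}

\begin{proof}
For a bounded probability density $v$,
$$
\int\Phi(v)\,dx+1+\log\delta=\int v\log(v+\delta)\,dx+\int\delta\log(1+v/\delta)\,dx,
$$
and the right-hand side tends to $\int v\log v\,dx$ as $\delta\downarrow0$. By Jensen's inequality, $-\int p_1\log p_1\,dx\leq\int(|x|^2+\frac d2\log\pi)p_1\,dx\leq N$. Thus \eqref{dH} with $a\equiv1$ and \eqref{pt} give
$$
\sum_{j=0}^{k-1}b_j\leq\log\|p_{2^{-k}}\|_\infty+N\leq Nk\ell_k,\qquad\text{where }\ b_j:=\int_{2^{-j-1}}^{2^{-j}}I(p_r)\,dr.
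$$
Put $n_k=\sum_{j\geq k}b_j(j-k+1)^{-2}$. Since $b_k+\dots+b_{k+l-1}\leq n_kl^2$, the time $2^{-k}$ is $n$-regular whenever $n\geq n_k\vee2$. Summing over dyadic blocks of indices, we find $n_0\leq N$ and
$$
\sum_{k=K}^{2K}n_k\leq2\sum_{j<4K}b_j+4(K+1)\sum_{j\geq4K}b_jj^{-2}\leq NK\ell_K.
$$
Chebyshev's inequality finishes the proof.
\end{proof}

For $0<t\leq1$ define
$$
\Theta(t)=\int_0^tr\,I(p_r)\,dr=\int_0^t\int_s^tI(p_r)\,dr\,ds,\qquad\omega(t)=\sum_{k\geq0}\Theta(2^{-k}t)^{1/2}.
$$
Both functions are non-decreasing. If $T$ is $n$-regular and $t\leq T$, then
\begin{equation}\label{theta}
\Theta(t)\leq Nnt\log_2^2(2T/t),\qquad\omega(t)\leq N\sqrt{nT}\,(t/T)^{1/3}.
\end{equation}
In particular $\omega(t)\leq Nt^{1/3}$.

The following lemma is the main estimate. It bounds the entropy production of $S_t$ by that of $P_t$, with a constant that does not involve $\nu$.

\begin{lemma}\label{fisher}
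For $v\in\cD$ and $0<T\leq1$,
$$
\int_{T/2}^TI(S_tv)\,dt\leq20\Lambda^2\,\frac{\Theta(T)}T.
$$
\end{lemma}

\begin{proof}
Put $q_t=S_tv$ and $A(t)=H_\delta(P_Tq_t)$. We first show that
\begin{equation}\label{Aprime}
A'(t)\leq\tfrac12I_\delta(q_t)+3\Lambda^2I(p_T).
\end{equation}
Let $Q=q_t+\delta$ and $R=P_TQ$. For fixed $y$ set
$$
j=P_T|\nabla_yQ|,\qquad z=|\nabla_y\log R|,\qquad\Sigma=R+R(\cdot+y).
$$
Since $P_T$ is symmetric and commutes with $\nabla_y$,
$$
A'(t)=\cE^a\big(q_t,P_T\Phi'(P_Tq_t)\big)\leq\frac\Lambda2\iint|\nabla_yQ|\,P_Tz=\frac12\iint\Lambda jz.
$$
Clearly $j\leq\Sigma$. The Cauchy--Schwarz inequality and \eqref{elem} give
$$
j^2\leq\Sigma\,P_T\Big(\frac{|\nabla_yQ|^2}{Q+Q(\cdot+y)}\Big)\leq\frac\Sigma2\,P_T(\nabla_yQ\,\nabla_y\log Q).
$$
We use Young's inequality where $z\leq1$ and the bound $j\leq\Sigma$ where $z>1$. Together with \eqref{elem} this yields
$$
\Lambda jz\leq\frac{j^2}\Sigma+\Lambda^2\Sigma\,z(z\wedge1)\leq\frac12P_T(\nabla_yQ\,\nabla_y\log Q)+3\Lambda^2\,\nabla_yR\,\nabla_y\log R.
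$$
Integrating, and using $I_\delta(P_Tq_t)\leq I(p_T)$, we obtain \eqref{Aprime}.

Now let $Y(t)=\int_t^TI_\delta(q_r)\,dr$ for $0<t\leq T$. By \eqref{dH}, $Y$ is bounded. Jensen's inequality gives $H_\delta(q_T)\leq A(T)$, so that
$$
Y(t)\leq H_\delta(q_T)-H_\delta(q_t)\leq\big[A(T)-A(t)\big]+\big[A(t)-H_\delta(q_t)\big].
$$
By \eqref{Aprime}, the first bracket is at most $\frac12Y(t)+3\Lambda^2TI(p_T)$. By \eqref{dH} with $a\equiv1$ and \eqref{jensen}, the second bracket equals
$$
\int_0^TI_\delta(P_rq_t)\,dr\leq\frac t2\,I_\delta(q_t)+\int_{t/2}^TI(p_r)\,dr.
$$
Consequently, for almost every $t$,
$$
(tY)'=Y-tI_\delta(q_t)\leq6\Lambda^2TI(p_T)+2\int_{t/2}^TI(p_r)\,dr.
$$
We integrate over $(0,T/2)$ and use $T^2I(p_T)\leq2\Theta(T)$. The result is
$$
\frac T2\,Y(T/2)\leq(6\Lambda^2+4)\,\Theta(T).
$$
Letting $\delta\downarrow0$ proves the lemma.
\end{proof}

Next we estimate how far $S_t$ moves mass. Write $\Gamma g=\int|\nabla_yg|^2\,\nu(dy)$.

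\begin{lemma}\label{move}
Let $v\in L_1\cap L_\infty$ and $0<t\leq1$. Then for all $g\in\cH$,
\begin{equation}\label{move1}
|(g,S_tv-v)|\leq N\omega(t)\,\|\Gamma g\|_\infty^{1/2}\,\|v\|_1.
\end{equation}
Moreover $\int S_tv\,dx=\int v\,dx$, and for all $T>0$,
\begin{equation}\label{move2}
\|P_T(S_tv-v)\|_1\leq NT^{-1/2}\omega(t)\,\|v\|_1.
\end{equation}
\end{lemma}

\begin{proof}
By linearity we may assume $v\in\cD$. For $q\in\cD\cap\cH$, the Cauchy--Schwarz inequality, the symmetry of $\nu$ and \eqref{elem} give
\begin{align*}
|\cE^a(g,q)|&\leq\frac\Lambda2\Big(\iint|\nabla_yg|^2\,(q+q(\cdot+y))\Big)^{1/2}\Big(\iint\frac{|\nabla_yq|^2}{q+q(\cdot+y)}\Big)^{1/2}\\
&\leq\Lambda\,\|\Gamma g\|_\infty^{1/2}\,I(q)^{1/2}.
\end{align*}
Also $(g,S_tv-v)=-\int_0^t\cE^a(g,S_sv)\,ds$. By Lemma \ref{fisher}, the integral of $I(S_sv)^{1/2}$ over $[2^{-k-1}t,2^{-k}t]$ is at most $N\Theta(2^{-k}t)^{1/2}$. Summing over $k$ proves \eqref{move1}.

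Take $g=\eta(\cdot/R)$, where $\eta\in C_0^\infty$ and $\eta(0)=1$. By \eqref{supp}, $\|\Gamma g\|_\infty\to0$ as $R\to\infty$. Hence $S_t$ preserves integrals.

Finally let $g\in C_0^\infty$. By Jensen's inequality,
$$
\frac d{ds}P_s\big[(P_{T-s}g)^2\big]=P_s\Gamma(P_{T-s}g)\geq\Gamma(P_Tg).
$$
Integration over $(0,T)$ gives $T\,\Gamma(P_Tg)\leq\|g\|_\infty^2$. This is the usual reverse Poincar\'e argument, cf.\ \cite{BGL}. Applying \eqref{move1} to $P_Tg$ we get \eqref{move2}.
\end{proof}

The last lemma of this section bounds $S_Tv$ from below by $P_Tv$ on a large set.

\begin{lemma}\label{relent}
For $v\in\cD$ and $T>0$,
$$
\int P_Tv\,\log^+\frac{P_Tv}{S_Tv}\,dx\leq1+4\Lambda\int_0^TI(P_tv)\,dt.
$$
\end{lemma}

\begin{proof}
Put $\rho=P_tv$, $Q=S_tv+\delta$ and $G(t)=\int\rho\log(Q/\delta)\,dx$. For $t>0$ both $\log(Q/\delta)$ and $\rho/Q$ belong to $\cH$, and
$$
G'(t)=-\cE\big(\rho,\log(Q/\delta)\big)-\cE^a(S_tv,\rho/Q)=\frac12\iint W.
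$$
Here, with $\tilde\rho=\rho(\cdot+y)$ and $z=\nabla_y\log Q$,
$$
W=a\big[\tilde\rho\,(e^{-z}-1+z)+\rho\,(e^z-1-z)\big]-(1+a)(\tilde\rho-\rho)z.
$$
We claim that $W\geq-4\Lambda(\tilde\rho-\rho)\log(\tilde\rho/\rho)$. Both sides are unchanged when $(\rho,\tilde\rho,z)$ is replaced by $(\tilde\rho,\rho,-z)$. So we may assume $\tilde\rho>\rho>0$, the remaining cases being trivial. If $z\leq0$, then $W\geq0$. If $z>0$, put $b=2(\tilde\rho-\rho)/\rho$ and note that $1+b\leq(\tilde\rho/\rho)^2$. Then
\begin{align*}
W&\geq a\rho\,(e^z-1-z-bz)\geq-a\rho\,\big((1+b)\log(1+b)-b\big)\\
&\geq-a\rho\,b\log(1+b)\geq-4\Lambda(\tilde\rho-\rho)\log(\tilde\rho/\rho).
\end{align*}
This proves the claim, and hence $G'(t)\geq-4\Lambda I(P_tv)$.

The function $s\log(1+s/\delta)$ is convex, so $\int P_Tv\,\log(1+P_Tv/\delta)\,dx\leq G(0)$. Therefore
$$
\int P_Tv\,\log\frac{P_Tv+\delta}{S_Tv+\delta}\,dx\leq G(0)-G(T)\leq4\Lambda\int_0^TI(P_tv)\,dt.
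$$
The negative part of the integrand on the left is at most $S_Tv$, since $\log s\leq s-1$. It remains to let $\delta\downarrow0$ and apply Fatou's lemma to the positive part.
\end{proof}

\section{Some oscillation estimates}\label{s4}

Let $w\in L_1\cap L_\infty$ satisfy $\int w\,dx=0$. Put
$$
w_t=S_tw,\qquad m(t)=\|w_t\|_1,\qquad m^*(t)=\sup_{0<s\leq t}(s/t)^{1/4}m(s).
$$
The function $m$ is non-increasing, and $m(t)\leq m^*(t)\leq\|w\|_1$. For $t'>t$ we have
\begin{equation}\label{mstar}
m^*(t')\leq\max\big\{(t/t')^{1/4}m^*(t),\,m(t)\big\}.
\end{equation}
In particular $m^*$ is non-increasing.

\begin{lemma}\label{step}
Let $T$ be $n$-regular. There are $\tau,\theta\in(0,1/2]$, depending only on $n$ and the structural constants, such that $\log(1/\tau)\leq N\log n$, $\log(1/\theta)\leq Nn\log^2n$ and
$$
m^*(32T)\leq(1-\theta)\,m^*(\tau T)+2\|P_Tw\|_1.
$$
\end{lemma}

\begin{proof}
Let $t=\tau T$ and $t_k=2^{-k}t$, where $\tau\leq1/2$ is chosen below. For $s\in(0,t]$,
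$$
w_{t+s}-w=(S_sw_t-w_t)+\sum_{k\geq1}(S_{t_k}w_{t_k}-w_{t_k}).
$$
We apply \eqref{move2} to each term and use \eqref{theta} and $m(t_k)\leq2^{k/4}m^*(t)$. This gives
$$
\|P_T(w_{t+s}-w)\|_1\leq NT^{-1/2}\sum_{k\geq0}\omega(t_k)m(t_k)\leq N_1\sqrt n\,\tau^{1/3}m^*(t)
$$
with some $N_1\geq1$. Choose $\tau=(4N_1\sqrt n)^{-3}$. Then
\begin{equation}\label{close}
\|P_Tw_{t+s}\|_1\leq\|P_Tw\|_1+\tfrac14m^*(t),\qquad\forall\,s\in(0,t].
\end{equation}
By \eqref{mstar}, $m^*(32T)\leq\max\{\frac12m^*(t),m(2T)\}$. So it is enough to prove
\begin{equation}\label{goal}
m(2T)\leq(1-\theta)\,m^*(t)+2\|P_Tw\|_1.
\end{equation}
This is clear if $m(t)\leq\frac12m^*(t)+2\|P_Tw\|_1$. Assume the contrary. Then \eqref{close} shows that $\|P_Tw_{t+s}\|_1\leq\frac12m(t)$ for all $s\in(0,t]$.

Since $\int w_t\,dx=0$, the functions $q^\pm=2(\pm w_t)^+/m(t)$ are probability densities. By Lemma \ref{fisher} there is $s\in[t/2,t]$ such that the probability densities $v^\pm=S_sq^\pm$ satisfy
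$$
I(v^+)+I(v^-)\leq N\Theta(t)/t^2.
$$
From \eqref{jensen}, \eqref{theta} and the regularity of $T$ we get
$$
\int_0^TI(P_rv^\pm)\,dr\leq tI(v^\pm)+\int_t^TI(p_r)\,dr\leq Nn\log_2^2(2/\tau).
$$
Hence Lemma \ref{relent} gives
$$
\int P_Tv^\pm\,\log^+\frac{P_Tv^\pm}{S_Tv^\pm}\,dx\leq M:=N_2\,n\log^2n.
$$
By Chebyshev's inequality, the set $E^\pm=\{S_Tv^\pm<e^{-8M}P_Tv^\pm\}$ satisfies $\int_{E^\pm}P_Tv^\pm\,dx\leq1/8$.

On the other hand,
$$
\|P_Tv^+-P_Tv^-\|_1=\frac2{m(t)}\|P_Tw_{t+s}\|_1\leq1,
$$
which means that $\int P_Tv^+\wedge P_Tv^-\,dx\geq1/2$. Integrating over the complement of $E^+\cup E^-$, we find
$$
\int S_Tv^+\wedge S_Tv^-\,dx\geq\theta:=\tfrac14e^{-8M}.
$$
Since $t+s+T\leq2T$, it follows that
$$
m(2T)\leq\frac{m(t)}2\,\|S_Tv^+-S_Tv^-\|_1\leq(1-\theta)\,m(t).
$$
Thus \eqref{goal} holds, and the lemma is proved.
\end{proof}

We now iterate over the regular times and remove the restriction on large jumps.

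\begin{theorem}\label{osc}
Let Assumption \ref{A} hold with $\beta\in[0,1)$. Condition \eqref{supp} is not assumed. There are constants $N,N_3$ and $c$ such that the following holds with
$$
r_K=e^{-N_3K\ell_K},\qquad\varepsilon_K=e^{-cK}\ \text{ if }\beta=0,\qquad\varepsilon_K=e^{-\sqrt K}\ \text{ if }\beta>0.
$$

(i) For $g\in L_\infty$ and $t>0$ the function $S_tg$ has a continuous version. If $K\geq1$ is an integer, $t\geq2^{5-K}$ and $|x-x'|\leq r_K$, then
$$
|S_tg(x)-S_tg(x')|\leq N\varepsilon_K\|g\|_\infty.
$$

(ii) For $\zeta\in C_0^\infty$ and $t>0$ we have $\|S_t\zeta-\zeta\|_\infty\leq N(\zeta)\,t^{1/3}$.
\end{theorem}

\begin{proof}
We may assume that $K$ is large. Let $\phi$ be an even, smooth, compactly supported probability density, and put $w=\phi(\cdot-x)-\phi(\cdot-x')$. We shall prove that
\begin{equation}\label{L1}
\|S_{2^{5-K}}w\|_1\leq N\varepsilon_K\qquad\text{if }|x-x'|\leq r_K,
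\end{equation}
with $N$ independent of $\phi$.

Suppose first that \eqref{supp} holds. Let $T\in[2^{-2K},2^{-K}]$ and $h=x-x'$. We use the gradient bound in \eqref{pt} on $B_2$ and the moment bound outside $B_2$. If $N_3$ is large, this gives
$$
\|P_Tw\|_1\leq\|p_T(\cdot+h)-p_T\|_1\leq N|h|e^{NK\ell_K}+2T/\kappa\leq N2^{-K}.
$$
Put $n=N_0\ell_K$, and let $\tau,\theta$ be as in Lemma \ref{step}. By Lemma \ref{regular} we can select $n$-regular times $T_1<\dots<T_J$ in $[2^{-2K},2^{-K}]$ such that
$$
32T_i\leq\tau T_{i+1},\qquad cK/\log n\leq J\leq K+1.
$$
Applying Lemma \ref{step} at each of these times, we get
$$
m(2^{5-K})\leq m^*(32T_J)\leq2e^{-\theta J}+NK2^{-K}.
$$
If $\beta=0$, then $n=N_0$ and $\theta J\geq cK$. If $0<\beta<1$, then $n\log^2n=o(\log K)$, so that $\theta J\geq\sqrt K$ for large $K$. This proves \eqref{L1}. Assertion (ii) follows by duality from \eqref{move1} and $\omega(t)\leq Nt^{1/3}$, and it is trivial for $t\geq1$.

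In the general case let $L^0$ be the operator obtained by restricting $\nu$ to $\{|y|\leq1\}$. The symbol changes by at most $2/\kappa$, so Assumption \ref{A} still holds with a smaller $\kappa$. The operator $L-L^0$ is bounded on every $L_p$, with norm at most $2\Lambda/\kappa$. By Duhamel's formula, $S_t-e^{tL^0}$ has norm at most $Nt$ on $L_1$ and on $L_\infty$. Hence \eqref{L1} and (ii) remain true.

Finally, if $t\geq2^{5-K}$, then
$$
|(S_tg)*\phi(x)-(S_tg)*\phi(x')|=|(g,S_tw)|\leq N\varepsilon_K\|g\|_\infty.
$$
So the mollifications of $S_tg$ are equicontinuous, and (i) follows on letting $\phi$ tend to the Dirac mass.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{s5}

\begin{proof}[Proof of Theorem \ref{main1} (ii)]
Here $r_K=e^{-N_3K}$. If $t<2^{5-K}$, then $1\leq2^{5-K}/t$. Together with Theorem \ref{osc} this shows that, for all $t\in(0,1]$ and $|x-x'|\leq r_K$,
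$$
|S_tg(x)-S_tg(x')|\leq N(e^{-cK}+2^{-K})\,t^{-1}\|g\|_\infty.
$$
Taking the largest admissible $K$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} (i) and \ref{main2}]
In the case of Theorem \ref{main2}, set $p=\infty$. In this proof the constants may depend on $p$. By homogeneity we may assume $(1+\lambda)\|u\|_\infty+\|f\|_{L_p(B_1)}\leq1$.

For $\mu\geq2$ let $R_\mu=(\mu-L)^{-1}=\int_0^\infty e^{-\mu t}S_t\,dt$. There is $\vartheta>0$ such that
\begin{equation}\label{res}
\|R_\mu g\|_\infty\leq N\mu^{-\vartheta}\|g\|_p.
\end{equation}
For $p=\infty$ this holds with $\vartheta=1$. If $p<\infty$, then $\beta=0$ and $|\xi|^\alpha\leq N(1+\Psi(\xi))$. Splitting the Fourier integral gives Nash's inequality
$$
\|g\|_2^{2+2\alpha/d}\leq N\big(\cE^a(g,g)+\|g\|_2^2\big)\|g\|_1^{2\alpha/d},
$$
which implies $\|S_tg\|_\infty\leq Ne^tt^{-d/\alpha}\|g\|_1$ by \cite[Theorem 2.1]{CKS}. Interpolation then yields \eqref{res} with $\vartheta=1-d/(\alpha p)$.

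Take $\eta\in C_0^\infty(B_1)$ with $0\leq\eta\leq1$ and $\eta=1$ on $B_{7/8}$, and put $v=\eta u$. Every $\varphi\in\cH$ vanishing outside $B_{3/4}$ satisfies $\cE^a(v,\varphi)=(g,\varphi)$, where
$$
g(x)=1_{B_{3/4}}(x)\Big(-f(x)-\lambda u(x)+\int\big((1-\eta)u\big)(x+y)\,a(x,y)\,\nu(dy)\Big).
$$
Only $|y|\geq1/8$ contributes to the integral, so $\|g\|_p\leq N$. The function $h=v-\mu R_\mu v-R_\mu g$ belongs to $\cH$. It satisfies $|h|\leq M$ for a constant $M$ independent of $\mu$, and
$$
\cE^a(h,\varphi)+\mu(h,\varphi)=0
$$
for all $\varphi$ as above.

We show that $h$ is small in $B_{1/2}$. Fix $\zeta\in C_0^\infty(B_{3/4})$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_{1/2}$, and put $z=\mu R_\mu\zeta$. By Theorem \ref{osc} (ii),
$$
\epsilon:=\|z-\zeta\|_\infty\leq N\mu^{-1/3}.
$$
Let $U=h+Mz$ and $\varphi=(U-M(1+\epsilon))^+$. Outside $B_{3/4}$ we have $z\leq\epsilon$, and hence $\varphi=0$ there. Therefore
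$$
0=\cE^a(U,\varphi)+\mu(U-M\zeta,\varphi)\geq\mu\|\varphi\|_2^2.
$$
Thus $h\leq M(1+\epsilon-z)\leq2M\epsilon$ in $B_{1/2}$. The same argument applies to $-h$. With \eqref{res} we obtain
$$
\|u-\mu R_\mu v\|_{L_\infty(B_{1/2})}\leq N(\mu^{-1/3}+\mu^{-\vartheta}).
$$

By Theorem \ref{osc} (i), the function $\mu R_\mu v$ is continuous, and
$$
|\mu R_\mu v(x)-\mu R_\mu v(x')|\leq N(\varepsilon_K+\mu2^{-K})\qquad\text{if }|x-x'|\leq r_K.
$$
Letting $\mu\to\infty$, we see that $u$ has a continuous version in $B_{1/2}$. Choosing $\mu=2^{K/2}$ with $K\geq2$, we get
$$
|u(x)-u(x')|\leq N(\varepsilon_K+e^{-cK}),\qquad\forall\,x,x'\in B_{1/2},\ |x-x'|\leq r_K.
$$
If $\beta=0$, this is a H\"older estimate. If $0<\beta<1$, then $r_K\geq\exp(-K^{3/2})$ for large $K$, and we take $K$ to be the integer part of $(\log(1/|x-x'|))^{2/3}$. The theorems are proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
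For $0<|h|\leq1$, the function $u_h=u(\cdot+h)-u$ is a weak solution of $Lu_h=f(\cdot+h)-f$ in $\bR^d$, with the coefficient
$$
a(x,y)=\frac{F'(\nabla_yu(x+h))-F'(\nabla_yu(x))}{\nabla_yu(x+h)-\nabla_yu(x)}.
$$
We set $a=1$ where the denominator vanishes. Since $F'$ is odd, \eqref{ell} holds. Theorem \ref{main1} with $p=\infty$, applied in every unit ball, gives
$$
[u_h]_{C^\gamma(\bR^d)}\leq N(\|u_h\|_\infty+|h|),
$$
with $N$ independent of $h$. We may assume that $1/\gamma$ is not an integer. The standard iteration of difference quotients \cite[Lemma 5.6]{CC} gives successively $u\in C^\gamma,C^{2\gamma},\dots$, and after finitely many steps $u$ is Lipschitz. Dividing the last display by $|h|$, we then obtain $\nabla u\in C^\gamma$.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{s6}

We construct two L\'evy processes with comparable L\'evy measures which, with high probability, leave the origin through disjoint open sets. The coefficient $a$ will imitate each process on its own set. In this section constants depend on $d$ and $\Lambda$.

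\medskip
\emph{Step 1. The measure.} Let $n_k=\lceil M\log(k+1)\rceil$, where $M$ is a large number chosen in Step 2. Divide the positive integers into consecutive intervals $F_1,G_1,F_2,G_2,\dots$, where $F_k$ and $G_k$ have $n_k$ elements each. Put $c_i=2^k$ for $i\in F_k\cup G_k$, and define
$$
\nu=\sum_{l=1}^d\sum_{i\geq1}c_i\big(\delta_{2^{-i}e_l}+\delta_{-2^{-i}e_l}\big).
$$
Since $c_i\leq2^{(i+1)/2}$, we have $\int|y|\,\nu(dy)<\infty$.

Given a large $\xi$, choose $i$ such that $2^{-i}\max_l|\xi_l|\in[1,2)$, and let $i\in F_k\cup G_k$. Then $\Psi(\xi)\geq2c_i(1-\cos1)\geq2^{k-1}$. Also $k\leq i\leq2kn_k$, so $k$ is at least a constant multiple of $i/\log i$, the constant depending on $M$. Hence Assumption \ref{A} holds with $\beta=1$.

Let $a_+(y)=\Lambda$ if $|y|=2^{-i}$ with $i\in\bigcup_kF_k$, and $a_+(y)=1$ otherwise. Define $a_-$ in the same way with $G_k$ in place of $F_k$. Let $X^\pm$ be the symmetric pure jump L\'evy process with L\'evy measure $a_\pm\nu$, started at $0$. By the lower bound for $\Psi$, the variable $X_s^\pm$ has a bounded density $q_s^\pm$ for every $s>0$.

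\medskip
\emph{Step 2. Two disjoint open sets.} For a block $E=F_k$ or $E=G_k$, put
$$
Z_E(x)=\frac1{n_k}\sum_{j\in E}\cos(\pi2^jx_1).
$$
Let $\sigma=2\sum_{m\geq0}(1-\cos(\pi2^{-m}))$, and define $\delta>0$ by
$$
2\delta=\min_{1/2\leq s\leq1}\big(e^{-\sigma s}-e^{-\sigma\Lambda s}\big).
$$
Put $\sigma_E=\sigma\Lambda2^k$ if $E=F_k$, and $\sigma_E=\sigma2^k$ if $E=G_k$. We claim that, if $M$ is large, the event
\begin{equation}\label{good}
\sup_{t\leq2^{-k}}\big|Z_E(X_t^+)-e^{-\sigma_Et}\big|\leq\delta/4\qquad\text{for all }k\geq1\text{ and }E\in\{F_k,G_k\}
\end{equation}
has probability at least $19/20$.

Let $L_+$ be the generator of $X^+$, and let $i_*=\max E$. Note that $c_i\leq2^{k+i-i_*}$ for $i>i_*$. A jump $\pm2^{-i}e_1$ with $i<j$ does not change $\cos(\pi2^jx_1)$. So for $j\in E$ this function is an eigenfunction of $-L_+$ with eigenvalue
$$
2\sum_{i\geq j}a_+(2^{-i}e_1)\,c_i\,\big(1-\cos(\pi2^{j-i})\big)=\sigma_E+O(2^k4^{j-i_*}).
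$$
Averaging over $j\in E$ gives $|L_+Z_E+\sigma_EZ_E|\leq N2^k/n_k$. Hence, for $t\leq2^{-k}$,
$$
Z_E(X_t^+)=1-\sigma_E\int_0^tZ_E(X_s^+)\,ds+\mathcal M_t+\rho_t,\qquad|\rho_t|\leq N/n_k,
$$
where $\mathcal M$ is a martingale starting at $0$. Solving this linear equation, we see that the supremum in \eqref{good} is at most $2\sup_{t\leq2^{-k}}|\mathcal M_t|+N/n_k$.

A jump $\pm2^{-i}e_1$ changes $Z_E$ by at most $2\pi n_k^{-1}2^{-(i-i_*)^+}$, and not at all if $i<\min E$. Therefore the jumps of $\mathcal M$ are bounded by $N/n_k$, and its predictable quadratic variation satisfies $\langle\mathcal M\rangle_{2^{-k}}\leq N/n_k$. We use Bernstein's inequality for martingales (see \cite{vdG}): if $|\Delta\mathcal M|\leq b$ and $\langle\mathcal M\rangle_t\leq V$, then
$$
\bP\Big(\sup_{s\leq t}|\mathcal M_s|\geq\epsilon\Big)\leq2\exp\Big(-\frac{\epsilon^2}{2(V+b\epsilon)}\Big).
$$
With $\epsilon=\delta/16$ and $M$ large, it shows that \eqref{good} fails with probability at most $4\sum_{k\geq1}(k+1)^{-cM}\leq1/20$. The claim is proved.

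Now put $D_k=Z_{G_k}-Z_{F_k}$ and
$$
\Omega_\pm=\bigcup_{k\geq1}\big\{x:\ \pm D_k(x)>\delta,\ \ \pm D_j(x)>-\delta\text{ for all }j<k\big\}.
$$
These sets are open. They are disjoint, because $|D_k|>\delta$ with opposite signs cannot occur at the same index $k$, and at different indices the two sets of conditions conflict at the smaller one. On the event \eqref{good}, for $t\in[2^{-k-1},2^{-k}]$ we have
$$
D_k(X_t^+)\geq3\delta/2,\qquad D_j(X_t^+)\geq-\delta/2\quad(j<k).
$$
Consequently, with probability at least $19/20$,
\begin{equation}\label{stay}
\{X_t^+:s\leq t\leq1/2\}\ \text{ has compact closure in }\Omega_+\text{ for every }s\in(0,1/2).
\end{equation}
Interchanging $F_k$ and $G_k$, we get the same statement for $X^-$ and $\Omega_-$.

\medskip
\emph{Step 3. The coefficient.} Define $a(x,y)=a_\pm(y)$ if both $x$ and $x+y$ lie in $\Omega_\pm$, and $a(x,y)=1$ in all other cases. Then \eqref{ell} holds. We claim that for every bounded open set $V\subset\Omega_+$ and all $s,t\in(0,1/4]$,
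\begin{equation}\label{dom}
(1_V,S_tq_s^+)\geq\bP(X_{s+t}^+\in V)-\tfrac1{20}.
\end{equation}

Let $S_t^\epsilon$ be the semigroup obtained by restricting $\nu$ to $\{|y|>\epsilon\}$. It belongs to a jump process $Y^\epsilon$ with bounded rates, which we start with the density $q_s^+$. Let $X_r^\epsilon$ be $X_s^+$ plus the sum of the jumps of $X^+$ in $(s,s+r]$ of size greater than $\epsilon$. From a point of $\Omega_+$, the processes $Y^\epsilon$ and $X^\epsilon$ jump into $\Omega_+$ at the same rates, and $Y^\epsilon$ jumps out of $\Omega_+$ at no greater rate than $X^\epsilon$. So they can be coupled to agree until $X^\epsilon$ leaves $\Omega_+$. Hence
$$
(1_V,S_t^\epsilon q_s^+)\geq\bP\big(X_r^\epsilon\in\Omega_+\text{ for all }r\leq t,\ X_t^\epsilon\in V\big).
$$
As $\epsilon\downarrow0$, the truncated forms increase to $\cE^a$. By the monotone convergence theorem for closed forms \cite{Si}, $S_t^\epsilon\to S_t$ strongly in $L_2$. Also $X_r^\epsilon\to X_{s+r}^+$ uniformly in $r\leq t$, almost surely. Fatou's lemma and \eqref{stay} now give \eqref{dom}. The same holds with minus signs.

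\medskip
\emph{Step 4. The solution.} Let $\lambda=20$ and $U=\{r<|x|<1/r\}$, where $r>0$ is so small that
$$
\int_0^{1/4}\lambda e^{-\lambda t}\,\bP(X_t^\pm\notin U)\,dt\leq\tfrac1{20}.
$$
This is possible because $X_t^\pm$ has a density. Put
$$
g=1_{\Omega_+\cap U}-1_{\Omega_-\cap U},\qquad u=\lambda(\lambda-L)^{-1}g,\qquad f=-\lambda g.
$$
Then $u\in\cH$, $|u|\leq1$, $Lu-\lambda u=f$ in $\bR^d$, and $f=0$ in $B_r$.

We have $g\geq2\cdot1_{\Omega_+\cap U}-1$, and by \eqref{stay}, $\bP(X_{s+t}^+\in\Omega_+)\geq19/20$. Thus \eqref{dom} gives, for $s,t\in(0,1/4]$,
$$
(g,S_tq_s^+)\geq\tfrac45-2\,\bP(X_{s+t}^+\notin U).
$$
For all other $t$ we use $(g,S_tq_s^+)\geq-1$. Since $(u,q_s^+)=\int_0^\infty\lambda e^{-\lambda t}(g,S_tq_s^+)\,dt$, it follows that
$$
\liminf_{s\downarrow0}\,(u,q_s^+)\geq\tfrac45(1-e^{-5})-\tfrac1{10}-e^{-5}>\tfrac12.
$$
In the same way $\limsup_{s\downarrow0}(u,q_s^-)<-\frac12$. Both $q_s^+$ and $q_s^-$ converge weakly to the Dirac mass at the origin as $s\downarrow0$. Therefore no version of $u$ is continuous there. The theorem is proved. \qed

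\end{document}
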